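# Higher Chow groups with modulus in characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over a field of characteristic zero we determine the Nisnevich motivic complex with modulus of Binda and Saito, integrally and in every weight, for divisors with simple normal crossing support. We compute all additive higher Chow groups of smooth affine schemes: they vanish outside the Milnor range. We construct the motivic spectral sequence with modulus. It converges to relative K-theory in the pro-system of multiples of the divisor, and in general no such spectral sequence exists for a fixed divisor.

## 1. Introduction

Miyazaki's Nisnevich topology with modulus [M1] belongs to a programme whose aim is a motivic theory that is not $\mathbb A^1$-invariant. The cycle-theoretic side of this programme is the complex $z^r(X|D,\bullet)$ of Binda and Saito [BS], which extends the additive cycles of Bloch and Esnault [BE]. The basic problem is to find out what this complex computes, and in particular whether it describes the relative K-theory $K(X,D)$.

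Throughout, $k$ is a field of characteristic zero and $X$ is smooth over $k$. Differential forms and Hochschild homology are taken over $\mathbb Q$. We put $\square=\mathbb A^1$, with faces $0$ and $1$.

Let $D$ be an effective Cartier divisor on $X$. The complex $z^r(X|D,\bullet)$ is generated, modulo degenerate cycles, by the subvarieties $V\subset X\times\square^n$ of codimension $r$ that are not contained in $D\times\square^n$, meet all faces properly, and satisfy the *modulus condition*
$$D\le \sum_i\{y_i=\infty\}$$
on the normalization of the closure of $V$ in $X\times(\mathbb P^1)^n$. Its homology is $CH^r(X|D,n)$. Its Nisnevich sheafification is $\mathbb Z(r)_{X|D}[2r]$. The additive higher Chow groups are
$$TCH^r(Y,n;m)=CH^r(Y\times\mathbb A^1\,|\,(m+1)(Y\times 0),\,n-1).$$

### Previous results

- Binda and Saito computed $\mathbb Z(1)_{X|D}$ [BS].
- Bloch–Esnault [BE] and Rülling [R] computed $TCH^r(k,r;m)$. Krishna and Park treated this Milnor range for regular semilocal rings $R$ [KP2]. The vanishing of $TCH^r(R,n;m)$ was known for $r>n$; see [GK, §1.2].
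- For $r<n$, Gupta and Krishna asked whether the pro-group $\{TCH^r(R,n;m)\}_m$ vanishes. They also recorded the additive Beilinson–Soulé conjecture, that each of these groups vanishes when $r<n/2$ [GK, §1.2].
- Rülling and Saito constructed a map $\tau_{\ge r}\mathbb Z(r)_{X|D}\to\mathcal K^M_{r,X|D}[-r]$ to their relative Milnor K-sheaf. They proved that it is an isomorphism on hypercohomology in degrees $\ge r+\dim X$ [RS].
- Iwasa and Kai proved that $K_0(X,D)_{\mathbb Q}\cong\bigoplus_r CH^r(X|D,0)_{\mathbb Q}$ for affine $X$ [IK]. Gupta and Krishna constructed cycle classes in higher relative K-groups for zero-cycles [GK].

### New results

**Theorem A.** *Let $Y$ be smooth and affine over $k$, and let $m,n\ge1$. Then*
$$TCH^r(Y,n;m)\cong\begin{cases}\Omega^{r-1}(Y)^{\oplus m}& n=r,\\ 0& n\ne r.\end{cases}$$

By passage to localizations, this answers the question of Gupta and Krishna and proves the additive Beilinson–Soulé conjecture in characteristic zero.

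It also has two negative consequences. First, $TCH^r(\mathbb Q,3;m)=0$ for all $r$, whereas $K_3(\mathbb Q[t]/t^{m+1},(t))\cong\mathbb Q^m$. So the spectral sequence expected in [KP1, (1.1)] does not exist for this modulus condition. Second, Park showed that the analogue of $TCH^2(k,3;1)$ for the "sup" modulus condition is nonzero [P]. So the conjecture of [KP1, §2], that the sum and sup conditions give the same groups, is false.

Now suppose that the support of $D$ is a simple normal crossing divisor with components $D_1,\dots,D_c$. For $A\subset\{1,\dots,c\}$ put $D_A=\bigcap_{a\in A}D_a$, with $D_\emptyset=X$. For a presheaf $H$, let $H(X;\partial)$ be the total fibre of the cube $A\mapsto H(D_A)$. Let $\mathbb Z(r)_{X,\partial}$ be the complex of Nisnevich sheaves obtained in this way from ordinary motivic cohomology. Put
$$\mathcal W^\bullet=\Omega^\bullet_X(\log D)(-D_{\rm red})\,\big/\,\Omega^\bullet_X(\log D)(-D),$$
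and let $\mathcal W^r_{\rm cl}$ be the kernel of $d$ in degree $r$.

**Theorem B.** *There is a distinguished triangle on $X_{\rm Nis}$*
$$\mathbb Z(r)_{X|D}\longrightarrow\mathbb Z(r)_{X,\partial}\xrightarrow{\ d\log\ }\mathcal W^r_{\rm cl}[-r].$$
*The cohomology sheaves are*
$$\mathcal H^i(\mathbb Z(r)_{X|D})\cong\begin{cases}\ker\big(\mathcal H^i(\mathbb Z(r)_X)\to\bigoplus_a\mathcal H^i(\mathbb Z(r)_{D_a})\big)& i<r,\\ \mathcal K^M_{r,X|D}& i=r,\\ 0& i>r.\end{cases}$$

Thus the Rülling–Saito map is an isomorphism, and the multiplicities of $D$ affect only the top cohomology sheaf. For reduced $D$ one gets ordinary relative motivic cohomology.

**Theorem C.** *Let $X$ be smooth and affine, and let $D$ be any effective Cartier divisor. For $j\ge0$ there are natural maps*
$$K_j(X,MD)_{\mathbb Q}\to\bigoplus_r CH^r(X|MD,j)_{\mathbb Q}$$
*which form an isomorphism of pro-groups indexed by $M$.*

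**Theorem D.** *Let $X$ be smooth and let $D$ have simple normal crossing support. There are a spectrum $K(X|D)$, a map $K(X,D)\to K(X|D)$, and a convergent spectral sequence*
$$E_2^{p,q}=H^{p-q}_{\rm Nis}(X,\mathbb Z(-q)_{X|D})\Longrightarrow K_{-p-q}(X|D).$$
*The maps $\{K_j(X,MD)\}_M\to\{K_j(X|MD)\}_M$ are isomorphisms of pro-groups for all $j$.*

We do not treat positive characteristic, and Theorem C is proved only with rational coefficients.

### Method

Section 3 identifies the rational cycle complex with K-theory with supports. The use of Grassmannians there goes back to Levine [L1], and the degree zero case is due to Iwasa and Kai [IK]. Section 4 uses a simplicial resolution in the spirit of the analytic K-theory of Kerz, Saito and Tamme [KST]. Section 5 applies it to a smooth quotient stack, an instance of Cox's construction, that encodes the modulus condition. Section 6 treats torsion by a variant of Suslin's rigidity argument [SV]. For related results on independence of multiplicities, see [M2].

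## 2. Supports

### Conventions

Let $E^r$ be the presheaf of spectra $Y\mapsto R\Gamma(Y,\mathbb Z(r))[2r]$ on smooth $k$-schemes. For a presheaf $H$ and a closed subset $V\subset Y$, put $H_V(Y)=\operatorname{fib}(H(Y)\to H(Y-V))$. For a family $\mathcal S$ of closed subsets, $H_{\mathcal S}$ is the colimit of the $H_V$. We use two standard facts.

1. The groups $\pi_jE^r_V(Y)$ are Bloch's higher Chow groups of codimension $r$ cycles supported on $V$ [V]. If $V$ has codimension $\ge r$, then $E^r_V(Y)$ is discrete and is the group of such cycles.
2. K-theory of smooth schemes has a natural filtration with graded pieces $E^r$ [L2]. It splits rationally, so $K_{\mathbb Q}\simeq\bigoplus_rE^r_{\mathbb Q}$ as presheaves [Ri].

Let $F$ be a cubical spectrum; only its face maps are needed for the following definition. Let $\bar F(n)$ be the total fibre of the restrictions to the faces $y_i=0$. The faces $y_i=1$ make $\bar F$ an augmented semisimplicial spectrum. Define $|F|$ as the cofibre of the map from its realization to $\bar F(0)$.

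The functor $|-|$ is exact, and it sends a constant object to its value. In all our examples the groups $\pi_jF$ have degeneracies. Then $\pi_j\bar F$ is their usual nondegenerate complex, and there is a spectral sequence
$$H_n(\pi_j\bar F)\Rightarrow\pi_{n+j}|F|.\tag{2.1}$$
We also write $|-|$ for simplicial and iterated realizations.

### The support families

Let $X=\operatorname{Spec}R$, and let $I\subset R$ be an ideal. Put $Y_{n,q}=X\times\square^n\times\Delta^q$, where $\Delta^q$ has coordinates $z_0,\dots,z_q$ with sum $1$. Let $F_d$ be the space of polynomials over $k$ of degree $\le d$ in each $y_i$ and of total degree $\le d$ in the $z_l$. Put
$$J_{n,q}=\sum_{d\ge1}I^dF_d.$$
Let $\mathcal S=\mathcal S(I)$ be the family of closed subsets of $Y_{n,q}$ on which some element of $1+J_{n,q}$ vanishes. These subsets do not meet $V(I)$. For fixed $r$, let $\mathcal G\subset\mathcal S$ consist of the members that meet every face in codimension $\ge r$. Both families are stable under the cubical and simplicial operators.

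For a multiplicative valuation, write $\|y\|=\max(1,|y|)$.

**Lemma 2.1.** *Let $I$ be the ideal of $D$. For an integral closed $V\subset X\times\square^n$ the following are equivalent:*

1. *$V$ is not contained in $D\times\square^n$ and satisfies the modulus condition.*
2. *Every valuation of $k(V)$ with $|R|\le1$ satisfies $\max_{g\in I}|g|\cdot\prod_i\|y_i\|\ge1$.*
3. *$V\in\mathcal S$.*

*Proof.* The normalized closure of $V$ is proper over $X$, and effectivity of a Cartier divisor on a normal scheme is tested by valuations. This gives (1)⇔(2).

The elements $g\prod_{i\in S}y_i$, for $g\in I$ and $S\subset\{1,\dots,n\}$, generate both the $R$-algebra $R+J_{n,0}$ and its ideal $J_{n,0}$. Condition (3) fails exactly when this ideal stays proper in the image of the algebra in $k(V)$. This happens exactly when some valuation with $|R|\le1$ is $<1$ on all these generators. ∎

It follows that
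$$z^r(X|D,\bullet)\simeq|E^r_{\mathcal G}(X\times\square^\bullet)|.$$
When $D$ has normal crossing support, the supports miss all the $D_a$. So this complex maps to $|E^r(X\times\square^\bullet;\partial)|\simeq E^r(X;\partial)$. This is the first map in Theorem B. For $D=\emptyset$ it is the usual comparison equivalence [L1, L2, V].

Define
$$P(X,I)=|K_{\mathcal S}(X\times\square^\bullet)|.$$
When $I$ is invertible, put $X_q=\operatorname{Spec}(R+J_{0,q})$ and $I_q=J_{0,q}$. Then $X_q=\operatorname{Spec}\operatorname{Sym}(I^{\oplus q})$ is a vector bundle over $X$, and $V(I_q)=D$ lies in its zero section. If $I=(f)$, then with $x_l=fz_l$ we have
$$X_q=\operatorname{Spec}R[x_0,\dots,x_q]/(\textstyle\sum x_l-f),\qquad I_q=(x_0,\dots,x_q).$$

**Lemma 2.2.** *For any presheaf of spectra $H$, pullback gives the following equivalences.*

1. *$|H_{\mathcal S}(Y_{\bullet,0})|\simeq|H_{\mathcal S}(Y_{\bullet,q})|$, and likewise for $\mathcal G$.*
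2. *$P(X,I)\simeq P(X_q,I_q)$, when $I$ is invertible.*

*Proof.* By (2.1), it suffices to contract $\Delta^q$, respectively the fibres of $X_q$, by a cubical homotopy that preserves supports.

For (1), use $z_l\mapsto y_{n+1}z_l$ for $1\le l\le q$. This preserves each $F_d$, hence $\mathcal S$. It maps the interior of every face of $\square\times\Delta^q$ smoothly to a face of $\Delta^q$, so it also preserves $\mathcal G$.

For (2), multiply the fibres by $y_{n+1}$. An element of $I_q^d\cap\operatorname{Sym}^e$ lies in $I_q^{\max(d,e)}$ and is multiplied by $y_{n+1}^e$. So $\mathcal S$ is preserved. ∎

## 3. A moving lemma

**Theorem 3.1.** *For $X$ smooth and affine, the map*
$$|E^r_{\mathcal G}(X\times\square^\bullet)|\to|E^r_{\mathcal S}(X\times\square^\bullet)|$$
*is a rational equivalence. Hence, if $I$ is the ideal of $D$,*
$$P(X,I)_{\mathbb Q}\simeq\bigoplus_r z^r(X|D,\bullet)_{\mathbb Q}.$$

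*Proof.* Put
$$Q(n,q)=\operatorname*{colim}_{Z\in\mathcal G}E^r_{\mathcal S}(Y_{n,q}-Z)_{\mathbb Q}.$$
We must show that $|Q(\bullet,0)|=0$. By Lemma 2.2 it suffices to show that $|Q(n,\bullet)|=0$ for each $n$. Fix $n$, and write $Q$ for this spectrum.

*Step 1: two-term complexes.* Consider the exact category of maps $s:\mathcal E\to\mathcal E'$ of vector bundles on $Y_{n,q}-Z$ that are invertible outside a member of $\mathcal S$. Let $\mathcal M_q$ be its colimit over $Z\in\mathcal G$.

Fix $W=Y_{n,q}-Z$ and $V=\{h=0\}$ with $h\in1+J_{n,q}$. Let $\mathcal C$ be the abelian category of maps of coherent sheaves on $W$ that are invertible outside $V$. Since $W$ is quasi-affine, every object of $\mathcal C$ is a quotient of a sum of objects $h^e:\mathcal O\to\mathcal O$ with $e\ge0$. Since $W$ is regular, the resolution theorem identifies $K(\mathcal C)$ with the K-theory of its subcategory of maps of bundles.

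The quotient of $\mathcal C$ by the objects supported on $V$ is $\operatorname{Coh}(W-V)$. Localization and additivity therefore show that
$$(\text{source},\text{cone}):K(\mathcal C)\to K(W)\oplus K_V(W)$$
is an equivalence. On maps of bundles, both functors commute with pullback. So the cone, followed by projection to weight $r$, gives a map $|K(\mathcal M_\bullet)|_{\mathbb Q}\to Q$ that is surjective on homotopy groups.

We now use Grayson's theorem [Gr, Theorem 10.5]. For a simplicial exact category that is linear over a contractible simplicial ring, here $k[\Delta^\bullet]$, it says that direct-sum K-theory and exact K-theory have the same realization. Thus $|K(\mathcal M_\bullet)|$ is the group completion of $\mathsf M=|\mathcal M_\bullet^{\simeq}|$, where $\simeq$ denotes the groupoid of isomorphisms.

It suffices to show that
$$\xi:\mathsf M\to\Omega^\infty Q$$
is null as a map of spaces. Indeed, the homology of the group completion is $H_*(\mathsf M)[\pi_0^{-1}]$. So the induced map from the group completion then vanishes on $\pi_0$ and on homology in positive degrees. The Hurewicz map of the rational infinite loop space $\Omega^\infty Q$ is injective. Hence the surjection above is zero, and $Q=0$.

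*Step 2: a universal bad locus.* Fix ranks $b,b'$ and put $e=\max(b,b')+r$. Let $\mathbb V$ be the space of triples $v=(s,\alpha,\alpha')$ of linear maps
$$s:k^b\to k^{b'},\qquad\alpha:k^e\to k^b,\qquad\alpha':k^e\to k^{b'}.$$
The open set $\mathbb V^\circ$ where $\alpha$ and $\alpha'$ are surjective has complement of codimension $>r$. The quotient $\mathbb H=\mathbb V^\circ/(GL_b\times GL_{b'})$ is a vector bundle over a product of Grassmannians.

Let $\delta\subset\mathbb H$ be the locus where $s$ is not invertible. The weight $r$ class of the universal cone lies in $\pi_0E^r_\delta(\mathbb H)_{\mathbb Q}$, so it is represented by a cycle. It therefore becomes null after we remove a closed subset $C\subset\delta$ of codimension $\ge r$ in $\mathbb H$. Fix a nullhomotopy.

Call $v\in\mathbb V$ *bad* if $s$ is not invertible and either $v\notin\mathbb V^\circ$ or $v$ maps to $C$. The bad locus is closed, invariant, and of codimension $\ge r$.

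Let $\mathcal N'_q$ be the groupoid of objects of $\mathcal M_q$ equipped with maps $\alpha:\mathcal O^e\to\mathcal E$ and $\alpha':\mathcal O^e\to\mathcal E'$. Let $\mathcal N_q\subset\mathcal N'_q$ consist of those whose bad locus lies in a member of $\mathcal G$. After removing that member, a neighbourhood of the support of the cone maps canonically to $\mathbb H-C$. By excision, the fixed nullhomotopies pull back to a nullhomotopy of $\xi$ on $|\mathcal N_\bullet|$.

The map $|\mathcal N'_\bullet|\to\mathsf M$ has the section $\alpha=\alpha'=0$. So it remains to prove that $|\mathcal N_\bullet|\to|\mathcal N'_\bullet|$ is an equivalence.

*Step 3: generic perturbation.* Both simplicial groupoids map to the simplicial groupoid of pairs $(\mathcal E,\mathcal E')$. Colimits of simplicial spaces commute with base change. We may therefore pull back along one $p$-simplex, given by a pair of bundles on $Y_{n,p}-Z$.

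Put $\mathcal V=\mathcal Hom(\mathcal E,\mathcal E')\oplus\mathcal E^{e}\oplus\mathcal E'^{e}$. The pullbacks are simplicial sets $N\subset N'$. A $q$-simplex of $N'$ is a map $\theta:[q]\to[p]$ together with a section $v$ of $\theta^*\mathcal V$. The section is defined outside a member of $\mathcal G$, and its component $s$ is invertible outside a member of $\mathcal S$.

Let $L\subset N'$ be a finite simplicial subset. We deform the pair $(L,L\cap N)$ into $N$. For a section $\sigma$ of $\mathcal V$, define a homotopy on $L\times\Delta[1]$ by
$$\big((\theta,v),\ \lambda:[q]\to[1]\big)\longmapsto(\theta,\ v+z_\lambda\,\theta^*\sigma),\qquad z_\lambda=\sum_{\lambda(l)=1}z_l.$$
Only finitely many nondegenerate simplices need to be checked.

Choose sections $\sigma_i$ generating $\mathcal V$, and take $\sigma=\sum c_i\sigma_i$ with $c_i\in I^d$. Suppose $s$ is defined and invertible where $h\ne0$, with $h\in1+J_{n,q}$. Let $s'$ be the perturbed map. Then
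$$\det(s^{-1}s')=1+h^{-u}\rho(c),$$
where $\rho$ is a polynomial in the $c_i$, without constant term, with coefficients in $\mathcal O(Y_{n,q})$. For large $d$ we have $\rho(c)\in J_{n,q}$. So $s'$ is invertible outside a member of $\mathcal S$, and the homotopy takes values in $N'$.

Choose a finite-dimensional $k$-space $\Gamma$ of such sections $\sigma$ that generates $\mathcal V$ outside $V(I)$. At a point outside $V(I)$ where $z_\lambda\ne0$, the $\sigma\in\Gamma$ for which the perturbed section is bad form a subset of codimension $\ge r$. Count dimensions in the incidence variety. For general $\sigma$, the bad locus then has codimension $\ge r$ in the part of each face where $z_\lambda\neq0$. There are no bad points over $V(I)$.

On $L\times\{1\}$ we have $z_\lambda=1$, so this end maps into $N$. On $(L\cap N)\times\Delta[1]$, the bad points with $z_\lambda=0$ are bad points of $v$. They already have codimension $\ge r$ in each face. So this subset also maps into $N$.

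Thus $N\to N'$ is a weak equivalence. ∎

## 4. Comparison with relative K-theory

Let $B$ be a smooth $k$-algebra graded by a lattice $\Lambda$, and let $\mathbb T$ be the dual torus. In the next proposition, $K(B)$ means the K-theory of $[\operatorname{Spec}B/\mathbb T]$, that is, of graded projective modules. We use equivariant localization, dévissage and homotopy invariance [T].

Let $g\in B$ be a homogeneous nonzerodivisor. Put
$$B_q=B[x_0,\dots,x_q]/(\textstyle\sum x_l-g),\qquad\deg x_l=\deg g.$$
This is a simplicial graded ring whose $l$-th face sets $x_l=0$. Let $J_q$ be the degree zero part of the ideal $(x_0,\dots,x_q)$, and put $T_q=(1+J_q)^{-1}B_q$. Both $B_\bullet$ and $T_\bullet$ are augmented over $B/g$, and $K(B_q)\simeq K(B)$.

**Proposition 4.1.** *The map*
$$|\operatorname{fib}(K(B_\bullet)\to K(T_\bullet))|\longrightarrow\operatorname{fib}(K(B)\to K(B/g))$$
*is a connective cover.*

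*Proof.* The ring $B_\bullet$ is the bar construction computing $B\otimes^L_{k[x]}k$, where $x\mapsto g$. So it resolves $B/g$.

The ring $T_\bullet$ also resolves $B/g$. To see this, let $b/h$ be an element of its augmentation ideal with all faces zero. Multiply $b$ and $h$ by degeneracies of suitable denominators, so that all faces of $b$ vanish. Choose $b'$ with $d_0b'=b$ and all other faces zero. Then $b'/s_0h$ has boundary $b/h$.

Fix a finite sum of shifts of the free graded module of rank one. Let $\mathcal A_q$ and $\mathcal A$ be its endomorphism rings over $T_q$ and $B/g$. Then $\mathcal A_\bullet$ resolves $\mathcal A$.

The kernel $\mathfrak n_q$ of $\mathcal A_q\to\mathcal A$ is a radical ideal. Indeed, for $\nu\in\mathfrak n_q$, the determinant of $1+\nu$ has degree zero and is congruent to $1$ modulo $(x_0,\dots,x_q)$, so it is a unit.

Hence $GL(\mathcal A_\bullet)\to GL(\mathcal A)$ is surjective, with contractible kernel $1+M_\infty(\mathfrak n_\bullet)$. The map $|BGL(\mathcal A_\bullet)^+|\to BGL(\mathcal A)^+$ is then a homology equivalence of connected H-spaces, hence an equivalence. Moreover $K_0(\mathcal A_q)\to K_0(\mathcal A)$ is injective, so the simplicial group $K_0(\mathcal A_\bullet)$ is constant.

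Pass to the colimit over the finite sums of shifts. The regular rings $T_q$ have no negative K-groups. So $|K(T_\bullet)|\to K(B/g)$ is bijective on $\pi_j$ for $j\ge1$ and injective on $\pi_0$. Thus the map in the proposition has cofibre in negative degrees. Its source is connective by dévissage. ∎

Let $I$ be the ideal of an effective Cartier divisor $D$ on $X=\operatorname{Spec}R$. Apply the proposition to $B=\bigoplus_{i\in\mathbb Z}I^i$ and $g=1\in I^{-1}$. Together with Lemma 2.2, this gives a natural map
$$\tau_{\ge0}K(X,D)\simeq|K_{\mathcal S}(X_\bullet)|\longrightarrow|K_{\mathcal S}(X_\bullet\times\square^\bullet)|\simeq P(X,I).\tag{4.1}$$
All supports here miss $V(I_q)\times\square^n=D\times\square^n$. So in the normal crossing case, (4.1) is a map over $K(X;\partial)$.

**Proposition 4.2.** *The maps (4.1) for the ideals $I^M$ induce isomorphisms of pro-homotopy groups. The changes of index required can be chosen independently of $(X,D)$.*

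*Proof.* By Lemma 2.2, the map (4.1) is the composite
$$|K_{\mathcal S}(X_\bullet)|\to|K_{\mathcal S}(Y_{0,\bullet})|\to|K_{\mathcal S}(Y_{\bullet,\bullet})|.$$

The morphism $X\times\Delta^q\to X_q$ is an isomorphism over $X-D$. So the fibre of the first map is given by K-theory with supports in those members of $\mathcal S$ that lie over $D$. We have
$$J_{0,q}(I^{M+1})\subset I\cdot J_{0,q}(I^M).$$
Hence such a support becomes empty under the transition from $M+1$ to $M$. The transition maps on these fibres are therefore null.

For the second map, note that any polynomial map between the spaces $\square^n\times\Delta^q$ pulls $F_d$ into $F_{Nd}$ for some $N$. It therefore pulls $\mathcal S(I^{NM})$ into $\mathcal S(I^M)$. So the pro-groups $\{\pi_jK_{\mathcal S(I^M)}(Y_{n,q})\}_M$ are functorial for all such maps.

The usual prism homotopy now shows that the simplicial complex in $q$ is independent of $n$, up to chain homotopy equivalence of complexes of pro-groups. All the spectra are connective, so the realization spectral sequences give the assertion. In each degree only finitely many polynomial maps are used, and they do not depend on $(X,D)$. ∎

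Theorem 3.1 and Proposition 4.2 prove **Theorem C**.

## 5. The computation for a fixed divisor

In this section $X=\operatorname{Spec}R$ has a smooth map $(t_1,\dots,t_c):X\to\mathbb A^c$ with $c\ge1$. The divisor $D$ is defined by $f=\prod_a t_a^{m_a}$, with all $m_a\ge1$. All K-theory and motivic cohomology in this section is rational.

**Theorem 5.1.** *The cofibre of $z^r(X|D,\bullet)_{\mathbb Q}\to\tau_{\ge0}E^r(X;\partial)$ is $\mathcal W^r_{\rm cl}(X)[r]$. The resulting map $\pi_rE^r(X;\partial)\to\mathcal W^r_{\rm cl}(X)$ is $d\log$. Every element of $\mathcal W^r_{\rm cl}(X)$ lies in its image after $X$ is replaced by a suitable affine open neighbourhood of $D$.*

### Step 1. A smooth model for the modulus condition

For $1\le a\le c$ and $1\le i\le n$, introduce variables $t'_a,u_i,s_{ai}$, and put
$$B^{(n)}=R[t'_a,u_i,s_{ai}]\big/\big(t_a-t'_a\textstyle\prod_is_{ai}\big).$$
Its spectrum is smooth over the affine space with these coordinates. Grade it by $\mathbb Z^{cn}$, with basis $e_{ai}$, by
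$$\deg s_{ai}=e_{ai},\qquad\deg t'_a=-\sum_ie_{ai},\qquad\deg u_i=\sum_am_ae_{ai}.$$
Let $\mathcal Y_n$ be the quotient stack. Put $f'=\prod_a t_a'^{\,m_a}$ and $\mathcal D_n=V(f')\subset\mathcal Y_n$.

The open substack where all the $s_{ai}$ are invertible is $X\times\square^n$, with coordinates
$$y_i=u_i\big/\prod_as_{ai}^{m_a}.$$
The face $y_i=\epsilon$ extends to a map $\mathcal Y_{n-1}\to\mathcal Y_n$, given by $u_i=\epsilon$ and $s_{ai}=1$ for all $a$.

Apply the construction of Section 4 to $(B^{(n)},f')$, and call the new variables $x'_l$. We obtain stacks $\mathcal Y_{n,q}$ with open part $X_q\times\square^n$, where $x_l=x'_l\prod_{a,i}s_{ai}^{m_a}$.

A monomial $t'^{\,w}x'^{\,\gamma}u^bs^\nu$ has degree zero exactly when
$$\nu_{ai}=w_a+m_a(|\gamma|-b_i),\qquad |\gamma|=\textstyle\sum_l\gamma_l.$$
In that case it equals $t^wx^\gamma y^b$. The inequalities $\nu_{ai}\ge0$ say that $w_a\ge m_a(\max_ib_i-|\gamma|)$ for all $a$. Since $f\in I_q$, it follows that the degree zero part of the ideal $(x'_0,\dots,x'_q)$ is
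$$\bigoplus_bI_q^{\max(1,b_1,\dots,b_n)}y^b.$$
This is exactly the set $J_{n,0}$ for the pair $(X_q,I_q)$. So the supports of Proposition 4.1 restrict to $\mathcal S(I_q)$ on $X_q\times\square^n$. We denote them by $\mathcal S$ as well.

Let $\mathcal V$ be any of these stacks, or a closed substack cut out by monomials in the $t'_a$. For a subset $S$ of the variables $s_{ai}$, let $\mathcal V_S$ be their zero locus. For a localizing invariant $H$, let $H^{\log}(\mathcal V)$ be the total cofibre of the cube $S\mapsto H(\mathcal V_S)$ of pushforwards.

The underlying cube of categories is the tensor product, over $\operatorname{Perf}(\mathcal V)$, of the pushforwards from the individual divisors. It therefore commutes with the pullbacks we use. These include the face maps, along which the divisors $s_{ai}=0$ for the omitted index $i$ become empty.

Restriction gives a map $H^{\log}(\mathcal V)\to H(\mathcal V^\circ)$, where $\mathcal V^\circ$ is the open part. For K-theory of smooth $\mathcal V$, with or without supports, it is an equivalence by localization and dévissage.

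Finally, let $H(\mathcal V;\partial)$ be the total fibre formed with the ordinary closed substacks $\{t'_a=0\text{ for }a\in A\}$. Since each divisor $t'_a=0$ lies in $\mathcal D_n$, we have
$$K(\mathcal Y_{n,S},\mathcal D_{n,S})=\operatorname{fib}\big(K(\mathcal Y_{n,S};\partial)\to K(\mathcal D_{n,S};\partial)\big).\tag{5.1}$$

### Step 2. Reduction to cyclic homology

We need three facts.

**(a)** *$K(\mathcal Y_{n,S};\partial)=0$ for $S\ne\emptyset$.*

If $s_{ai}\in S$, the $a$-th relation becomes $t_a=0$. Then $t'_a$ is a free polynomial variable, and homotopy invariance applies.

**(b)** *$K(\mathcal D_{n,S};\partial)\simeq HC(\mathcal D_{n,S};\partial)[1]$, through the natural maps $K\to HC^-\leftarrow HC[1]$.*

Both $\operatorname{fib}(K\to HC^-)$ and $HP$ are nilinvariant and satisfy excision for associative $\mathbb Q$-algebras [Go, Co, CQ]. For a graded ring $C$, apply these theorems to the ring with local units $\bigoplus_{\chi,\chi'}C_{\chi-\chi'}$, whose modules are the graded $C$-modules.

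Nilinvariance lets us replace $f'$ by $t'_1\cdots t'_c$. Excision for the Milnor squares of the components then shows that both invariants vanish on $(\mathcal D_{n,S};\partial)$. This gives (b).

**(c)** *$HH(\mathcal D_{n,S};\partial)$ is connective. Hence so is $HC(\mathcal D_{n,S};\partial)$.*

Hochschild homology of $R$-linear categories commutes with étale base change in $R$ [WG]. So we may assume that $R=R_0[t_1,\dots,t_c]$, with $R_0$ a polynomial ring over $k$. Then $B^{(n)}=R_0[t',u,s]$. The total fibre is the summand of the cyclic bar complex that has positive degree in each $t'_a$, and this is connective.

Now apply Proposition 4.1 to each $\mathcal Y_{n,S}$. For $S\ne\emptyset$, its target (5.1) is connective by (a)–(c), so the map is an equivalence. For $S=\emptyset$, its cofibre lies in negative degrees. Taking total cofibres over $S$ gives
$$|K_{\mathcal S}(X_\bullet\times\square^n)|\simeq\tau_{\ge0}\operatorname{fib}\big(K(X\times\square^n;\partial)\to HC^{\log}(\mathcal D_n;\partial)[1]\big).$$
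The last spectrum inside the fibre is $1$-connective. So we may move $\tau_{\ge0}$ onto the first one. Realize in $n$ and use Lemma 2.2. We obtain a cofibre sequence
$$P(X,(f))\to\tau_{\ge0}K(X;\partial)\to\Theta,\qquad\Theta=|HC^{\log}(\mathcal D_\bullet;\partial)|[1].\tag{5.2}$$

### Step 3. Logarithmic Hochschild homology

The next lemma is a form of Bass's fundamental theorem.

**Lemma 5.2.** *Let $\mathcal V=[\operatorname{Spec}C[s_1,\dots,s_N]/\mathbb T]$, where $C$ is a graded noetherian $\mathbb Q$-algebra and the $s_e$ are homogeneous variables. Then $HH_*^{\log}(\mathcal V)\to HH_*(\mathcal V^\circ)$ is injective. Its image is the part of nonnegative degree in every $s_e$.*

*Proof.* First take one variable $s$. Then $\mathcal V$ is a line bundle over $\mathcal V_0=[\operatorname{Spec}C/\mathbb T]$. Let $\mathbb P=\mathcal V\cup\mathcal V^-$ be its projective completion, where $\mathcal V^-$ has coordinate $s^{-1}$.

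By the projective bundle formula, pullback identifies $HH(\mathcal V_0)$ with the cofibre of the zero-section pushforward $HH(\mathcal V_0)\to HH(\mathbb P)$. Mayer–Vietoris then gives
$$\operatorname{cofib}\big(HH^{\log}(\mathcal V)\to HH(\mathcal V^\circ)\big)\simeq\operatorname{cofib}\big(HH(\mathcal V_0)\to HH(\mathcal V^-)\big).$$

The automorphism $s\mapsto2s$ acts compatibly on all these objects, and locally finitely on their homotopy groups. By the cyclic bar construction, its eigenvalues on $HH_*^{\log}(\mathcal V)$ are of the form $2^j$ with $j\ge0$. On the displayed cofibre they are of the form $2^j$ with $j<0$. The long exact sequence proves the assertion.

These restrictions on eigenvalues persist when we invert other variables or take total cofibres with respect to them. So the general case follows by inverting one variable at a time. ∎

### Step 4. The homotopy groups of $\Theta$

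We have $HH_*(X;\partial)=\Omega^*_X(\log D)(-D_{\rm red})$. We claim that the map
$$HH(X;\partial)\to|HH^{\log}(\mathcal D_\bullet;\partial)|\tag{5.3}$$
induces on homotopy groups the projection onto $\mathcal W^*(X)$.

By étale base change we may again take $R=R_0[t_1,\dots,t_c]$. Decompose by the degree $w$ in the variables $t$. The total fibre $\partial$ keeps exactly the degrees with all $w_a\ge1$.

The monomial $t^wy^b$ has degree $w_a-m_ab_i$ in $s_{ai}$. Put $d(w)=\min_a\lfloor w_a/m_a\rfloor$. Lemma 5.2 gives, compatibly with faces,
$$HH^{\log}_*(\mathcal D_n;\partial)=\bigoplus_{w_1,\dots,w_c\ge1}HH_*(R/f)_w\otimes_{\mathbb Q}\big(\Omega^*_{\le d(w)}\big)^{\otimes n}.$$
Here $\Omega^*_{\le d}$ is the space of forms over $\mathbb Q[y]$ of degree $\le d$, where $y$ and $dy$ both have degree one.

The nondegenerate complex of $(\Omega^*_{\le d})^{\otimes\bullet}$ is the tensor algebra on the kernel of restriction to $y=0$. Its differential is the alternating sum of the restrictions to $y=1$. If $d=0$, it is $\mathbb Q$ in degree zero. If $d\ge1$, tensoring with $y$ contracts it.

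So only the degrees $w$ with $f\nmid t^w$ survive. In those degrees $HH(R/f)_w=HH(R)_w$, because the cyclic bar complexes agree. This proves the claim.

The map (5.3) is $S^1$-equivariant, so Connes' operator on $\mathcal W^*(X)$ is $d$. The complex $\mathcal W^\bullet(X)$ is acyclic. Indeed, it has a finite filtration with quotients
$$\Omega^\bullet(\log D)(-D')\big/\Omega^\bullet(\log D)(-D'-D_a),\qquad D'\ge D_{\rm red}.$$
On such a quotient, contraction with the logarithmic Euler field along $D_a$ is a nullhomotopy of multiplication by the multiplicity of $D_a$ in $D'$. This multiplicity is invertible in $k$.

Connes' exact sequence now gives
$$\pi_j\Theta\cong\mathcal W^{j-1}(X)/d\mathcal W^{j-2}(X)\xrightarrow[\ \sim\ ]{d}\mathcal W^j_{\rm cl}(X).\tag{5.4}$$
By (b), the resulting map $K_j(X;\partial)\to\mathcal W^j_{\rm cl}(X)$ is induced by the Dennis trace, which is $d\log$ on symbols.

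### Step 5. Weights

The first map of (5.2) respects the decomposition $K=\bigoplus E^r$. By Theorem 3.1, $\Theta$ is therefore the direct sum over $r$ of the cofibres in Theorem 5.1. It remains to show that $\pi_j\Theta$ has pure weight $j$.

By (5.4), replacing $X$ by an affine open neighbourhood $X'$ of $D$ does not change $\Theta$, and hence does not change its weight summands. So it suffices to lift generators of $\mathcal W^j_{\rm cl}(X)$ to $\pi_jE^j(X';\partial)$. This will also prove the last assertion of the theorem. We may assume $j\ge1$, since $\mathcal W^0_{\rm cl}=0$.

In $\mathbb A^j_{\mathbb Q}$ let $V=\{1+x_1\cdots x_j=0\}\cong\mathbb G_m^{j-1}$, and let $\partial$ refer to the coordinate hyperplanes. We have $E^j(\mathbb A^j;\partial)=0$. So there is a class $\eta\in\pi_jE^j(\mathbb A^j-V;\partial)$ with residue $\{x_2,\dots,x_j\}$ along $V$.

Up to sign, $\eta$ has the same residues on $\mathbb A^j$ as the symbol $\{1+x_1\cdots x_j,x_2,\dots,x_j\}$. At the generic point the two therefore differ by a class from $\mathbb Q$. It follows that
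$$d\log\eta=\pm\frac{dx_1\wedge\dots\wedge dx_j}{1+x_1\cdots x_j}.$$

The group $\Omega^{j-1}(\log D)(-D_{\rm red})$ is spanned by forms $b_1\,db_2\wedge\dots\wedge db_j$ in which every $t_a$ divides some $b_i$. By acyclicity, their differentials span $\mathcal W^j_{\rm cl}(X)$.

Given such a form, put $\beta=b_1\cdots b_j$ and $e_N=\sum_{i\le N}\beta^i/i!$. Let $X'=\{e_N\ne0\}$, which contains $D$. Map $X'$ to $\mathbb A^j-V$ by
$$x_1=b_1\sum_{i=1}^N\beta^{i-1}/i!,\qquad x_i=b_i\quad(i\ge2).$$
Each $D_a$ maps into a coordinate hyperplane. So $\eta$ pulls back to a class in $\pi_jE^j(X';\partial)$. Its image under $d\log$ is
$$\pm\frac{e_{N-1}}{e_N}\,db_1\wedge\dots\wedge db_j.$$
For large $N$ we have $f\mid\beta^N$, and then this equals $\pm db_1\wedge\dots\wedge db_j$ in $\mathcal W^j$. This proves Theorem 5.1. ∎

## 6. Finite coefficients

**Proposition 6.1.** *Let $(R,f)$ be one of the following:*

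1. *$R=R_0[t]$ with $R_0$ smooth over $k$, and $f=t^{m+1}$.*
2. *The henselian local ring of $X$ at a point of $D$, with a local equation $f$ of $D$, where $D$ has simple normal crossing support.*

*Then the cycle complex of $\operatorname{Spec}R$ with modulus $f$ is acyclic modulo every prime $\ell$.*

In case (2) this complex is the Nisnevich stalk, because proper intersection with faces and condition (3) of Lemma 2.1 spread out.

*Proof.* Congruences of cycles are taken modulo $\ell$. The maps $(y_i,y_{i+1})\mapsto y_iy_{i+1}$ preserve $\mathcal G$. They supply degeneracies for the augmented semisimplicial group of Section 2. By Moore normalization, every homology class is represented by a cycle $Z$ on $\operatorname{Spec}R\times\square^n$ all of whose faces are $\equiv0$.

*Step 1: a nullhomotopy that misses $D$.* We construct a cycle $W$ on $\operatorname{Spec}R\times\square^{n+1}$ that meets the faces properly and is disjoint from $f=0$. Its face $y_{n+1}=1$ will be $Z$, and all its other faces will be $\equiv0$.

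In case (1), pull $Z$ back along $t\mapsto ty_{n+1}$.

In case (2), write $R=\kappa\{t_1,\dots,t_d\}$ for the henselization of a polynomial ring, with $f$ a monomial divisible by $t=t_1$. Put $R'=\kappa\{t_2,\dots,t_d\}$. The cycle $Z$ extends to a cycle $Z_C$ over a connected affine Nisnevich neighbourhood $C$ of the origin of $\mathbb A^1_{R'}$. After shrinking $C$, the cycle $Z_C$ meets the faces properly, misses $f=0$, and has all faces $\equiv0$. We may also assume that $t=0$ cuts out a section $o$ of $C$ over $R'$.

We first compactify $C$. Let $C'$ be the normalization of $\mathbb P^1_{R'}$ in $C$. The maps
$$H^1(C',\mathcal O((g-1)o))\to H^1(C',\mathcal O(go))$$
are surjections of finite $R'$-modules, so they are bijective for large $g$. Hence $\mathcal O(go)$ has a section that generates it along $o$. This gives $\varphi:C'\to\mathbb P^1_{R'}$ with $\varphi^*\infty=go$.

Let $\Sigma\subset\mathbb P^1_{R'}$ be the union of the zero section, the image of $C'-C$, and the image of the locus where $\varphi$ is not quasi-finite. It is closed and disjoint from $\infty$. Replace $C$ by $\varphi^{-1}(\mathbb P^1-\Sigma)$, and let $\bar C$ be the Stein factorization of $\varphi$. Then $C$ is open in $\bar C$, the divisor $o$ is ample, and $C$ lies in an affine open subset of $\bar C$.

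The curve $C_R=C\times_{R'}R$ has two sections: $\sigma_0=o$ and the tautological section $\sigma_1$. Let $T\subset\bar C_R$ be the union of $(\bar C-C)_R$ and the fibre over $\operatorname{Spec}R/t$. The two sections have the same restriction to $T$. So $\sigma_1-\sigma_0$ defines a class in $\operatorname{Pic}(\bar C_R,T)$.

By Kummer theory, $\operatorname{Pic}(\bar C_R,T)/\ell$ embeds in $H^2_{\text{ét}}(\bar C_R,j_!\mu_\ell)$, where $j$ is the inclusion of the complement of $T$. This group vanishes by proper base change, since $T$ contains the closed fibre. So our class is the $\ell$-th power of a line bundle $L$ with a trivialization on $T$.

For large $e$, the section of $L(e\sigma_0)|_T$ given by this trivialization and the canonical section of $\mathcal O(e\sigma_0)$ lifts to a global section $\gamma$. We obtain two sections $P_0,P_1$ of one line bundle that agree on $T$ and have divisors
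$$\operatorname{div}P_0=\ell\operatorname{div}\gamma+\sigma_0,\qquad\operatorname{div}P_1=\sigma_1+e\ell\sigma_0.$$

Let $H$ be the zero scheme of $(1-y)P_0+yP_1$. It is proper over $R[y]$ and contained in $C_R\times\square$, so it is finite over $R[y]$. As a locally principal subscheme of a smooth curve, it is then also flat. Over $\operatorname{Spec}R/t$ it is supported on $\sigma_0$.

The fibres of $R'\to R$ are geometrically integral. Indeed, for a domain $R''$ finite over $R'$, the ring $R\otimes_{R'}R''=R''\{t\}$ embeds in $R''[[t]]$. The divisor $H$ contains no fibre of $C_R\times\square\to C$ over $C-o$, because it misses the part of that fibre lying over $\operatorname{Spec}R/t$. So $H$ is flat over $C-o$. The same holds for its restrictions to $y=0$ and $y=1$.

Pull $Z_C$ back to $H\times\square^n$ and push it forward to $\operatorname{Spec}R\times\square^{n+1}$, with $y=y_{n+1}$. Call the result $W$. It meets the faces properly by the flatness just proved. Since $Z_C$ misses $o$, the formulas for $\operatorname{div}P_0$ and $\operatorname{div}P_1$ give the required faces, and $W$ misses $t=0$. It misses the other components of $f=0$ because the construction is over $R'$.

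*Step 2: restoring the modulus.* Since $W$ misses $f=0$, it lies in a hypersurface $1+f\rho(y)=0$. So for some $N\ge1$, every valuation on $W$ with $|R|\le1$ satisfies
$$|f|\prod_i\|y_i\|^N\ge1.\tag{6.1}$$

Let $\alpha(w)$ be $w^N$ plus a constant. Let $\beta(w)$ be the polynomial part of $w^N(1-1/w)^{-1/\ell}$ plus a constant. Then
$$\deg\big(w\alpha^\ell-(w-1)\beta^\ell\big)\le\ell N+1-N.\tag{6.2}$$
By choosing the constants in $k$, we can make the roots of $\alpha\beta$ avoid any given finite set. Put
$$\Phi(y,y',w)=(1-y)\,w\alpha^\ell+y\,(w-1)\big((1-y')\alpha+y'\beta\big)^\ell.$$
This polynomial is monic in $w$, so it defines a finite correspondence from $\square^2$ to $\square$. Let $\Gamma$ be its face $y'=1$. We have the following properties.

- Modulo $\ell$, the faces $y=0$, $y=1$ and $y'=0$ of $\Phi$ are $w=0$, $w=1$ and $w=y$ respectively.
- On $\Phi=0$ we have $\|w\|\le\|y\|\,\|y'\|$. This holds because the coefficient of $w^{\ell N+1-j}$ has degree $\le j$ in each of $y$ and $y'$.
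- On $\Gamma$ we have $\|w\|^N\le\|y\|$, by (6.2).

Write $\Phi_i^*$ and $\Gamma_i^*$ for the action on the $i$-th cube coordinate of a cycle. Over any face of $\square^2$, a component of $\Phi=0$ is either flat over the $w$-line or has constant $w$. In the second case, evaluation at a vertex shows that $w$ is $0$, $1$, or a root of $\alpha\beta$.

A given cycle meets $\{w=w_0\}$ improperly on some face for only finitely many $w_0$. So for general constants these operations are defined on any given finite set of cycles. They preserve proper intersection with faces and commute with faces.

Apply $\Gamma_1^*,\dots,\Gamma_{n+1}^*$ successively to $W$, choosing new constants each time. Call the result $W'$. By (6.1) and the third property, $W'$ satisfies the modulus condition. Put $Z_0=Z$ and $Z_i=\Gamma_i^*Z_{i-1}$. By the first property, the boundary of $W'$ is $\equiv\pm Z_n$.

By the second property, each $\Phi_i^*Z_{i-1}$ satisfies the modulus condition. Its boundary is $\equiv\pm(Z_i-Z_{i-1})$. Hence $Z$ is a boundary modulo $\ell$. ∎

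## 7. Proofs of Theorems A, B and D

**Proof of Theorem A.** Take $X=Y\times\mathbb A^1$ and $f=t^{m+1}$. By Proposition 6.1, the additive higher Chow groups are uniquely divisible. By homotopy invariance, $E^r(X;\partial)=0$. So Theorem 5.1 gives
$$z^r(X|D,\bullet)\simeq\mathcal W^r_{\rm cl}(X)[r-1].$$
Finally,
$$\mathcal W^r_{\rm cl}(X)=\bigoplus_{w=1}^md\big(t^w\,\Omega^{r-1}(Y)\big)\cong\Omega^{r-1}(Y)^{\oplus m}.\qquad∎$$

**Proof of Theorem B.** The first map is an equivalence away from $D$. Let $R=\kappa\{t_1,\dots,t_d\}$ be the henselian local ring at a point of $D$.

The stalk of $\mathbb Z(r)_{X|D}$ has uniquely divisible cohomology by Proposition 6.1. The same holds for $\mathbb Z(r)_{X,\partial}$: by rigidity [SV], every vertex of its defining cube agrees modulo $\ell$ with the motivic cohomology of $\kappa$. So Theorem 5.1 gives the triangle integrally. The local identifications of the cone glue, because they are induced by the map $d\log$, which is surjective on stalks.

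The commuting retractions $t_a\mapsto0$ of $R$ split the cube. Hence
$$H^i(R;\partial;\mathbb Z(r))=\ker\Big(H^i(R,\mathbb Z(r))\to\bigoplus_aH^i(R/t_a,\mathbb Z(r))\Big).$$
This vanishes for $i>r$. Together with the surjectivity of $d\log$, it gives the cohomology sheaves for $i\ne r$.

It also identifies the stalk of $\mathcal H^r(\mathbb Z(r)_{X|D})$ with a subgroup of $K^M_r(R)$. This subgroup consists of the classes that vanish on every $D_a$ and whose $d\log$ lies in $\Omega^r(\log D)(-D)$.

By [RS], the stalk of $\mathcal K^M_{r,X|D}$ is the subgroup of $K^M_r(R)$ generated by the symbols
$$\{1+fb_1,b_2,\dots,b_r\},\qquad b_1\in R,\quad b_2,\dots,b_r\in R[1/f]^\times.$$
These symbols satisfy both conditions. Conversely, the cycle map of [RS] shows that the image of $\mathcal H^r(\mathbb Z(r)_{X|D})$ lies in $\mathcal K^M_{r,X|D}$. So the two subgroups coincide. ∎

**Proof of Theorem D.** Let $\mathcal P$ be the Nisnevich sheafification of $P(-,I)_{\mathbb Q}$ on affine étale $X$-schemes, where $I$ is the ideal of $D$. Let $\mathcal K_\partial$ be the sheaf $K(-;\partial)$. Define
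$$\mathcal K_{X|D}=\mathcal K_\partial\times_{(\mathcal K_\partial)_{\mathbb Q}}\mathcal P,\qquad K(X|D)=R\Gamma(X_{\rm Nis},\mathcal K_{X|D}).$$

The three terms of the fibre product carry compatible motivic filtrations. By Theorem 3.1, the $r$-th graded piece of $\mathcal K_{X|D}$ is
$$\big(\mathbb Z(r)_{X,\partial}\times_{\mathbb Q(r)_{X,\partial}}\mathbb Q(r)_{X|D}\big)[2r].$$
This is $\mathbb Z(r)_{X|D}[2r]$, because the cone in Theorem B is rational. The $r$-th step of the filtration has $(r-1)$-connective stalks, and $X_{\rm Nis}$ has finite cohomological dimension. This gives the convergent spectral sequence.

Consider the sheaf $K(-,D)=\operatorname{fib}(\mathcal K_\partial\to K(D;\partial))$. The spectrum $K(D;\partial)$ is rational, because K-theory with finite coefficients is nilinvariant and excisive on $\mathbb Q$-algebras [W]. On affines it is $1$-connective, by (b) and (c) of Section 5 with $n=0$. The stalks of $\mathcal K_\partial$ are connective by the retractions above. So $K(-,D)$ has connective stalks.

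The map (4.1) therefore sheafifies to a map $K(-,D)\to\mathcal K_{X|D}$ over $\mathcal K_\partial$. Both sheaves map to $\mathcal K_\partial$ with rational cofibre, so the cofibre of this map is rational. Its homotopy sheaves are pro-zero in $M$ by Proposition 4.2, whose bounds are uniform. Finite cohomological dimension gives the same conclusion for global sections. ∎
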